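\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{a4wide,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Heat equations with measurable coefficients]{Local backward uniqueness and null controllability of heat equations with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the heat equation with a bounded measurable, time-independent conductivity in dimension $n\ge3$. For a Baire generic conductivity of large enough contrast, which may be scalar and two-valued, a local solution that vanishes on a set of positive measure at one instant vanishes at all earlier times. No boundary condition is needed. This leads to a sharp geometric criterion for fixed and moving controls: an initial state can be driven to zero from every neighbourhood of a closed space-time set if and only if it vanishes at the starting point of each continuous path that avoids the set. The criterion is sufficient for all conductivities. The proof rests on a uniformly elliptic medium that stores the history of a local mean temperature.
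\end{abstract}

\maketitle

\section{Introduction}

Null controllability is one of the basic properties of parabolic equations. With regular coefficients, any initial state can be driven to zero, in any time, by a control acting on any open set (\cite{FI,LR}). How much of this survives in a heterogeneous medium is a long-standing question.

Let $\Omega\subset\R^n$ be a bounded connected open set, $T>0$, $Q=(0,T)\times\Omega$ and $\Sigma=(0,T)\times\partial\Omega$. We consider
\begin{equation}\label{heat}
\left\{\begin{array}{ll}
y_t-\dv(A(x)\nabla y)=u&\text{in }Q,\\[1mm]
y=0&\text{on }\Sigma,\\[1mm]
y(0)=y_0&\text{in }\Omega,
\end{array}\right.
\end{equation}
with $y_0\in L^2(\Omega)$ and $u\in L^2(Q)$. We say that $y_0$ is \emph{null controllable from} a measurable space-time set if $y(T)=0$ for some control $u$ vanishing outside that set.

For $\kappa\ge1$ and an open set $U$, let $\mathcal M_\kappa(U)$ be the class of measurable symmetric matrix fields on $U$ with $\kappa^{-1}I\le A\le\kappa I$. Let $\mathcal S_\kappa(U)$ be the subclass of scalar fields $a(x)I$, and $\mathcal T_\kappa(U)$ the subclass of two-phase media, for which $a(x)\in\{\kappa^{-1},\kappa\}$. All three are complete for the $L^1$ distance when $U$ is bounded.

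When $n=1$, null controllability holds for $BV$ coefficients (\cite{FZ}) and in fact for all bounded measurable ones (\cite{AE}). In higher dimensions it is known for piecewise smooth coefficients with smooth interfaces (\cite{DOP,LRR}) and for stratified media (\cite{BDL}). On the other hand, unique continuation can fail for H\"older continuous matrices when $n\ge3$ (\cite{Miller,Plis}), and there may even be a compactly supported eigenfunction (\cite{Filonov}). We refer to \cite{Holder,OpenAI} for recent work on rough scalar conductivities in the elliptic setting.

A compactly supported eigenfunction rules out null controllability from a fixed region disjoint from its support. This obstruction is quite limited. It imposes just one linear condition on $y_0$, and it disappears as soon as the control passes over the support. It therefore leaves two questions open. Which initial states remain null controllable in a rough medium? And can null controllability be restored by moving the control, as happens in viscoelasticity (\cite{CRZ})?

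We answer both questions for $n\ge3$, for the class $\mathcal M_\kappa$ as a whole and for its typical members. The answers follow from a uniqueness property of local solutions. A weak solution of
\begin{equation}\label{local}
v_t=\dv(A\nabla v)\quad\text{in }(t_0,t_1)\times U,\qquad v\in L^2(t_0,t_1;H^1_{\rm loc}(U)),
\end{equation}
is continuous on $(t_0,t_1]\times U$ by the theorem of De Giorgi, Nash and Moser (\cite{LSU}).

\begin{theorem}\label{BU}
Let $n\ge3$. There is $\kappa_n>1$ with the following property. Let $\kappa\ge\kappa_n$, and let $\mathcal X$ be one of $\mathcal M_\kappa(\Omega)$, $\mathcal S_\kappa(\Omega)$, $\mathcal T_\kappa(\Omega)$. Then there is a dense $G_\delta$ set $\mathcal G\subset\mathcal X$ such that, for every $A\in\mathcal G$, every connected open set $U\subset\Omega$ and every solution of \eqref{local},
$$
\big|\{x\in U\;|\;v(t_1,x)=0\}\big|>0\quad\Longrightarrow\quad v\equiv0\ \text{ in }(t_0,t_1]\times U.
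$$
\end{theorem}

This is false for the Laplacian, even when $U=\R^n$ (\cite{Jones}). Classical backward uniqueness theorems require a boundary condition, or a growth condition in an unbounded domain (see e.g. \cite{ESS}). Theorem \ref{BU} shows, for instance, that no nonzero state can be driven to zero by a control acting on the whole of $\partial\Omega$.

To describe the consequences for \eqref{heat}, we need the following notion.

\begin{definition}
Let $F\subset[0,T]\times\overline\Omega$ be closed. A path $\gamma\in C([0,T];\Omega)$ \emph{evades} $F$ if $(t,\gamma(t))\notin F$ for all $t\in[0,T]$. We write
$$
E(F)=\{\gamma(0)\;|\;\gamma\text{ evades }F\},\qquad F_\delta=\{(t,x)\in Q\;|\;\dist((t,x),F)<\delta\}.
$$
\end{definition}

The set $E(F)$ is open, because small translates of an evading path still evade $F$. The absence of evading paths is one of the five geometric hypotheses under which the Carleman weight of \cite{CRZ} is constructed. Here it turns out to be the exact condition.

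\begin{theorem}\label{NC}
Let $F\subset[0,T]\times\overline\Omega$ be closed.

{\rm(i)} Let $n\ge1$, $A\in\mathcal M_\kappa(\Omega)$ and $\delta>0$. Every $y_0$ that vanishes on $E(F)$ is null controllable from $F_\delta$, with $\|u\|_{L^2(Q)}\le C(\kappa,\delta,T)\|y_0\|_{L^2(\Omega)}$.

{\rm(ii)} Let $n\ge3$ and $A\in\mathcal G$. If $y_0$ is null controllable from $F$, then it vanishes on $E(F)$.

Consequently, for $A\in\mathcal G$, a state is null controllable from $F_\delta$ for all $\delta>0$ if and only if it vanishes on $E(F)$. In particular, \eqref{heat} is null controllable from every $F_\delta$ if and only if no continuous path evades $F$.
\end{theorem}

\begin{corollary}\label{cor}
Let $n\ge3$, $A\in\mathcal G$ and $T>0$.

{\rm(i)} A state that is null controllable from $(0,T)\times\omega$, with $\omega\subset\Omega$ open, vanishes outside $\overline\omega$.

{\rm(ii)} If $r$ is smaller than the inradius of $\Omega$, then \eqref{heat} is not null controllable from a ball of radius $r$ whose centre follows any continuous curve, even if the ball sweeps $\Omega$ many times.

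{\rm(iii)} Nevertheless, \eqref{heat} is approximately controllable from every subset of $Q$ of positive measure.
\end{corollary}

Part (i) of Theorem \ref{NC} is an elementary cut-off estimate. The substance of the paper lies in Theorem \ref{BU} and in part (ii), which are new to our knowledge.

The mechanism is that of equations with memory, where hidden ordinary differential equations obstruct null controllability (\cite{CRZ,GI,HP}). We construct a medium in a ball in which the mean $h(t)$ of the temperature over a fixed hypersurface drives a family of equations
$$
Z_\lambda'=-\lambda Z_\lambda+\beta_\lambda h(t).
$$
Each $Z_\lambda$ is a linear functional of the temperature in the ball, so they all vanish when the temperature does. The exponents are numerous enough for M\"untz approximation, and this forces $h$ to be small in the past. Many tiny copies of this medium can be inserted in any given one. A moment argument of the same type shows that no nonzero state is null controllable on the half-line (\cite{MZ}).

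The plan is the following. Section \ref{s2} proves the positive result. Section \ref{s3} studies a degenerate two-dimensional model with one input. In Section \ref{s4} we realize this model inside a uniformly elliptic medium and prove the remaining statements. Section \ref{s5} collects some open questions.

\section{Duality and the observability inequality}\label{s2}

The adjoint system of \eqref{heat} is
\begin{equation}\label{adj}
w_t+\dv(A\nabla w)=0\ \text{ in }Q,\qquad w=0\ \text{ on }\Sigma,\qquad w(T)=w_T\in L^2(\Omega).
\end{equation}

\begin{proposition}\label{obs}
Let $A\in\mathcal M_\kappa(\Omega)$ and $\delta>0$. The solutions of \eqref{adj} satisfy
$$
\int_{\Omega\setminus E(F)}|w(0)|^2dx\le C(\kappa,\delta,T)\int_{F_\delta}|w|^2dxdt.
$$
\end{proposition}

\begin{proof}
Put $r=\min(\delta/4,T)$, and let $d_\Omega$ be the geodesic distance in $\Omega$. Let $\mathcal C$ be the set of points $(t,x)\in[0,T]\times\Omega$ such that the graph of every $\gamma\in C([t,T];\Omega)$ with $\gamma(t)=x$ meets $F$. Let $\varrho$ be the distance to $\mathcal C$ in the metric $|t-t'|+d_\Omega(x,x')$, with $\varrho=\infty$ if $\mathcal C$ is empty. Define
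$$
\zeta=(1-\varrho/r)_+\,\min\big(1,(T-t)/r\big).
$$
Then $0\le\zeta\le1$, $|\zeta_t|\le2/r$ and $|\nabla\zeta|\le1/r$. Also $\zeta(T)=0$, and $\zeta(0)=1$ on $\Omega\setminus E(F)$. We claim that
\begin{equation}\label{mono}
\nabla\zeta=0\quad\text{and}\quad\zeta_t\ge0\qquad\text{a.e. in }Q\setminus F_\delta.
\end{equation}

Fix $(t,x)\in Q\setminus F_\delta$, and set $J=(t-2r,t+2r)\cap[0,T]$ and $U=\{d_\Omega(x,\cdot)<2r\}$. The set $J\times U$ misses $F$, and $U$ is path connected. Suppose that $(t',x')\in J\times U$ is not in $\mathcal C$, so that some path issued from it avoids $F$. Any $(t'',x'')\in J\times U$ with $t''\le t'$ and $t''<T$ can be joined, inside $J\times U$, to a point of that path at a time later than $t''$. Hence $(t'',x'')\notin\mathcal C$. Points of $J\times U$ with $t''=T$ are not in $\mathcal C$ either.

It follows that $\mathcal C\cap(J\times U)=J'\times U$, where $J'$ is empty or a final subinterval of $J$, and that $J'$ is empty if $T\in J$. Thus, near $(t,x)$, either $\zeta=0$ or $\zeta(t',x')=(1-\dist(t',J')/r)_+$. This proves \eqref{mono}.

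Multiplying \eqref{adj} by $\zeta^2w$, we get
\begin{align*}
\frac{d}{dt}\int_\Omega\zeta^2w^2&=2\int_\Omega\big(\zeta\zeta_tw^2+\zeta^2A\nabla w\cdot\nabla w+2\zeta w\,A\nabla w\cdot\nabla\zeta\big)\\
&\ge2\int_\Omega\big(\zeta\zeta_t-A\nabla\zeta\cdot\nabla\zeta\big)w^2.
\end{align*}
Integration in time and \eqref{mono} give the result, with $C=4/r+2\kappa/r^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{NC} (i)]
If $y_0=0$ on $E(F)$, then $w|_{F_\delta}\mapsto-\int_\Omega y_0w(0)$ is a well-defined linear functional on a subspace of $L^2(F_\delta)$, of norm at most $C^{1/2}\|y_0\|_{L^2}$. Represent it by $u\in L^2(F_\delta)$. Then $\int_\Omega y(T)w_T=\int_\Omega y_0w(0)+\int_{F_\delta}uw=0$ for every $w_T$.
\end{proof}

\section{A two-dimensional model}\label{s3}

Let $D=(0,\pi/2)\times(0,\pi)$, with coordinates $(s,\vartheta)$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and the norm of $L^2(D)$, with the measure normalized so that $\|1\|=1$. Set
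$$
\mathcal W=\{f\in H^1(D)\;|\;f_\vartheta/\cos s\in L^2(D)\},\qquad\mathcal V=\{f\in\mathcal W\;|\;f(\pi/2,\cdot)=0\}.
$$
Every $f\in\mathcal W$ has a constant trace on $\{s=\pi/2\}$. Indeed, the variance of $f(s,\cdot)$ is continuous in $s$, and by Poincar\'e's inequality it is integrable against $\cos^{-2}s$.

For an integer $m\ge1$, let $\chi_m$ be the characteristic function of $(0,1/m)^2$ and let $\varepsilon=m^{-10}$. Define
$$
q_0(f,g)=(f_s,g_s)+2\Big(\frac{f_\vartheta}{\cos s},\frac{g_\vartheta}{\cos s}\Big),\qquad b_m(f,g)=(\chi_mf_s,g_s),\qquad q_m=q_0+\varepsilon b_m.
$$
By an eigenpair of $q_m$ we mean $(\lambda,\Phi)\in\R\times\mathcal V$ with $\|\Phi\|=1$ and $q_m(\Phi,f)=\lambda(\Phi,f)$ for all $f\in\mathcal V$. The form $q_m$ dominates the Dirichlet integral on the rectangle $D$. Hence there is an orthonormal basis of eigenfunctions, and at most $C\mu$ eigenvalues are below $\mu+1$ for $\mu\ge1$. In this section $c$ and $C$ denote absolute positive constants.

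The form $q_0$ has explicit eigenfunctions. For $l\ge1$ put $\nu_l=\frac12+(\frac14+2l^2)^{1/2}$, so that $\nu_l(\nu_l-1)=2l^2$ and $\nu_l\ge2$. For even $i\ge0$, let $G$ be the multiple of $(\cos s)^{\nu_l}C_i^{\nu_l}(\sin s)$ with $G(0)=1$, where $C_i^\nu$ is the Gegenbauer polynomial. By \cite[\S4.7]{Szego},
\begin{equation}\label{G}
G''=\Big(\frac{2l^2}{\cos^2s}-\mu\Big)G,\qquad G'(0)=0,\qquad\mu=(i+\nu_l)^2.
\end{equation}
Thus $\phi=G(s)\cos l\vartheta$ belongs to $\mathcal V$ and satisfies
\begin{equation}\label{phi}
q_0(\phi,f)=\mu(\phi,f)\quad\forall\,f\in\mathcal V,\qquad(\phi,1)=0.
\end{equation}

We first select many well separated eigenvalues.

\begin{lemma}\label{sep}
There is a set $\mathcal E$ of numbers $\mu=(i+\nu_l)^2$, with $i$ even and $l\ge1$, whose elements are at distance at least $1/4$ from each other and at least $2$ from the squares of integers, and such that
$$
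\sum_{\mu\in\mathcal E\cap[m,m^{3/2}]}\frac1\mu\longrightarrow\infty\qquad\text{as }m\to\infty.
$$
\end{lemma}

\begin{proof}
Let $L=10^k$ with $k\ge3$, and consider the $L^2/2$ pairs with $L\le l<2L$, $0\le i<L$ and $i$ even. They give $L<\sqrt\mu<5L$. We have $\nu_l=\frac12+\sqrt2\,l+e_l$ with $0<e_l<1/(11L)$. Moreover $\dist(\sqrt2\,d,\Z)\ge1/(4d)$ for integers $d\ge1$. Hence two pairs with different $l$ satisfy
$$
|\sqrt\mu-\sqrt{\mu'}|\ge\frac1{4L}-\frac1{11L}\ge\frac1{7L}.
$$
The same lower bound is obvious for distinct pairs with the same $l$. Therefore $|\mu-\mu'|\ge2/7$.

At most $85L$ of these numbers lie within distance $2$ of a square. After discarding them, at least $L^2/4$ remain, and their reciprocals add up to at least $1/100$. Let $\mathcal E$ be the union of these blocks. The number of blocks contained in $[m,m^{3/2}]$ tends to infinity.
\end{proof}

The modes \eqref{phi} have mean zero, so they do not respond to a boundary input that is constant in $\vartheta$. The perturbation $\varepsilon b_m$ makes them respond.

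\begin{lemma}\label{vis}
Let $m$ be large and $\mu\in\mathcal E\cap[m,m^{3/2}]$. Then $q_m$ has an eigenpair $(\lambda,\Phi)$ with
$$
|\lambda-\mu|\le1,\qquad|(\Phi,1)|\ge e^{-4\sqrt\mu}.
$$
\end{lemma}

\begin{proof}
\emph{Step 1: the function $\phi$.} Up to the point where $2l^2\cos^{-2}s=\mu$ we have $|G''|\le\mu|G|$, so $|G|\le\cosh(\sqrt\mu\,s)$. Beyond that point $G^2$ is convex and vanishes at $\pi/2$, so it is nonincreasing. Hence
\begin{equation}\label{phinorm}
\|\phi\|\le e^{2\sqrt\mu}.
\end{equation}
Next, $\mu-2l^2\ge\nu_l\ge2$ and $\mu m^{-2}\le m^{-1/2}$. For large $m$ and $0<s,\vartheta<1/m$, it follows that $1\le\mu-2l^2\cos^{-2}s\le\mu$, and then
\begin{equation}\label{small}
\tfrac12\le G(s)\le1,\qquad\tfrac s2\le-G'(s)\le\mu s\le m^{1/2},\qquad\cos l\vartheta\ge\tfrac12.
\end{equation}

\emph{Step 2: functions of $s$ alone.} For $|\lambda-\mu|\le1$ and $g=g(s)$, let $R_\lambda g$ be the solution of $-f''-\lambda f=g$ with $f'(0)=f(\pi/2)=0$. The spectrum of this problem consists of the odd squares, which are at distance at least $1$ from $\lambda$. Therefore
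\begin{equation}\label{res}
\|R_\lambda g\|\le\|g\|,\qquad\|(R_\lambda g)'\|^2\le(\mu+2)\|g\|^2,
\end{equation}
and $q_0(R_\lambda g,f)-\lambda(R_\lambda g,f)=(g,f)$ for all $f\in\mathcal V$. Put
$$
\psi=R_\mu1=\frac1\mu\Big(\frac{\cos(\sqrt\mu\,s)}{\cos(\sqrt\mu\,\pi/2)}-1\Big).
$$
On $(0,1/m)$ the derivative $\psi'$ has constant sign and $|\psi'|\ge s/2$. By \eqref{small},
\begin{equation}\label{lower}
|b_m(\psi,\phi)|\ge c\,m^{-4}.
\end{equation}

\emph{Step 3: comparison.} Let $(\lambda_k,\Phi_k)$ be an orthonormal eigenbasis of $q_m$, and let $\mathcal I=\{k\;|\;|\lambda_k-\mu|\le1\}$. Set
$$
\psi_*=\sum_{k\notin\mathcal I}\frac{(1,\Phi_k)}{\lambda_k-\mu}\,\Phi_k\in\mathcal V,\qquad\psi-\psi_*=\sum_k\alpha_k\Phi_k.
$$
The equation for $\psi$ gives $(\lambda_k-\mu)(\psi,\Phi_k)=(1,\Phi_k)+\varepsilon b_m(\psi,\Phi_k)$. Hence
$$
\alpha_k=\frac{\varepsilon\,b_m(\psi,\Phi_k)}{\lambda_k-\mu}\qquad(k\notin\mathcal I).
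$$
Bessel's inequality for the inner product $q_m$ yields $\sum_k\lambda_k^{-1}|b_m(\psi,\Phi_k)|^2\le\|\psi'\|^2\le\mu+2$. Since $\lambda_k/|\lambda_k-\mu|\le\mu+1$ for $k\notin\mathcal I$, we obtain
$$
\sum_{k\notin\mathcal I}\lambda_k\alpha_k^2\le C\varepsilon^2\mu^3.
$$
For $k\in\mathcal I$, testing the equation for $R_{\lambda_k}\psi$ with $\Phi_k$ gives
$$
\alpha_k=(\psi,\Phi_k)=-\varepsilon\,b_m(R_{\lambda_k}\psi,\Phi_k).
$$
Thus $|\alpha_k|\le C\varepsilon\mu$ by \eqref{res}. As $\#\mathcal I\le C\mu$, we conclude that
$$
\|(\psi-\psi_*)_s\|^2\le\sum_k\lambda_k\alpha_k^2\le C\varepsilon^2\mu^4.
$$
Together with \eqref{small}, this gives $|b_m(\psi-\psi_*,\phi)|\le C\varepsilon\mu^2m^{1/2}\le Cm^{-13/2}$. By \eqref{lower}, $|b_m(\psi_*,\phi)|\ge c\,m^{-4}$ for large $m$.

\emph{Step 4: conclusion.} By \eqref{phi} and the definition of $\psi_*$,
$$
\varepsilon\,b_m(\psi_*,\phi)=q_m(\psi_*,\phi)-\mu(\psi_*,\phi)=-\sum_{k\in\mathcal I}(1,\Phi_k)(\Phi_k,\phi).
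$$
Hence $\mathcal I$ is not empty, and \eqref{phinorm} gives $c\,m^{-14}\le C\mu\,e^{2\sqrt\mu}\max_{k\in\mathcal I}|(1,\Phi_k)|$. Since $m\le\mu$, the lemma follows.
\end{proof}

The next lemma is a finite form of the approximation behind the theorem on bounded moments (\cite{MR}).

\begin{lemma}\label{mom}
Let $0<\sigma\le\tau/8$ and $d=16/\tau$. For large $m$ there are a finite set $\Lambda_m\subset[m-1,\infty)$ of eigenvalues of $q_m$ and numbers $c_\lambda$, $\lambda\in\Lambda_m$, with these properties:

{\rm(i)} the elements of $\Lambda_m$ are at distance at least $d$ from each other, and each has a normalized eigenfunction with $|(\Phi,1)|\ge e^{-5\sqrt\lambda}$;

{\rm(ii)} $|c_\lambda|\le e^{\lambda\tau/2}$;

{\rm(iii)} $P_m(t)=\sum_{\lambda\in\Lambda_m}c_\lambda e^{-\lambda t}$ converges in $L^2(0,\tau)$ to the characteristic function of $(0,\sigma)$ as $m\to\infty$.
\end{lemma}

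\begin{proof}
Fix an integer $N\ge4(d+2)$. Apply Lemma \ref{vis} to every $N$-th element of $\mathcal E\cap[m,m^{3/2}]$. The resulting eigenvalues satisfy (i). Their reciprocals are at most $1/(m-1)$, and the sum of the reciprocals tends to infinity. We may thus choose a subset $\Lambda_m$ with
$$
\sigma-\frac1{m-1}\le\sum_{\lambda\in\Lambda_m}\frac1\lambda\le\sigma.
$$
Let $X$ be a sum of independent exponential random variables with rates $\lambda\in\Lambda_m$. Then
$$
P_m(t):=\mathbb P(X>t)=\sum_{\lambda\in\Lambda_m}c_\lambda e^{-\lambda t},\qquad c_\lambda=\prod_{\lambda'\ne\lambda}\frac{\lambda'}{\lambda'-\lambda}.
$$
The mean of $X$ tends to $\sigma$ and its variance is at most $\sigma/(m-1)$. This proves (iii).

In the product, the factors with $\lambda'\le\lambda/2$ have modulus at most $1$. Those with $\lambda'\ge2\lambda$ are at most $e^{2\lambda/\lambda'}$. Among the others, the $j$-th one on either side of $\lambda$ has modulus at most $2\lambda/(jd)$. Since $x^p/p!\le e^x$, we get $|c_\lambda|\le e^{2\lambda\sigma+4\lambda/d}\le e^{\lambda\tau/2}$.
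\end{proof}

\section{Backward uniqueness for typical conductivities}\label{s4}

From now on $n\ge3$. For a ball $B$ and $\tau>0$, let $\mathcal K(A,B,\tau)$ be the set of solutions of $v_t=\dv(A\nabla v)$ in $(-\tau,0)\times B$ with
$$
\|v\|_{L^2(-\tau,0;H^1(B))}\le1.
$$
These functions are bounded in $C([-\tau,0];L^2_{\rm loc}(B))$. They are also uniformly H\"older continuous on compact subsets of $(-\tau,0]\times B$ (\cite[Ch.~III]{LSU}). Both bounds are uniform in $A\in\mathcal M_\kappa(B)$.

\subsection{A medium with memory}

We lift the model of Section \ref{s3} to
$$
\mathcal N=(-\pi/2,\pi/2)\times\T^{n-1},\qquad\T=\R/2\pi\Z,
$$
with coordinates $(z_0,z_1,\dots,z_{n-1})$ and with Lebesgue measure normalized to have mass one. The coordinate $s$ will be $|z_0|$. The coordinate $\vartheta$ will oscillate faster and faster near $\partial\mathcal N$, which compensates for the singular factor $\cos^{-2}s$. To double its frequency we turn squares through a right angle, a device borrowed from Depauw's example for the transport equation (\cite{Depauw}).

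Let $\beta:\R/4\Z\to\partial[-1,1]^2$ run clockwise at constant speed, and let $o=(\pi/2,\pi/2)$. Define maps $\mathsf R_\theta$ of $[0,\pi]^2$ onto itself by
$$
\mathsf R_\theta\big(o+\rho\beta(\varphi)\big)=o+\rho\beta(\varphi+\theta),\qquad0\le\rho\le\pi/2.
$$
They preserve area, since the area element is $2\rho\,d\rho\,d\varphi$. They are jointly Lipschitz in $\theta$ and in the point, and $\mathsf R_\theta^{-1}=\mathsf R_{-\theta}$. Moreover $\mathsf R_0$ is the identity and $\mathsf R_1(a,b)=(b,\pi-a)$.

Put $\langle a\rangle=\dist(a,2\pi\Z)$ and $s_j=\frac\pi2(1-2^{-j})$ for $j\ge0$. Let $z^{(j)}$ stand for $z_1$ if $j$ is even and for $z_2$ if $j$ is odd. In the layer $s_j\le s=|z_0|\le s_{j+1}$ define
\begin{equation}\label{twist}
(\vartheta,\xi)=\mathsf R_{\theta}\Big(\big\langle2^jz^{(j)}\big\rangle,\big\langle2^{j+1}z^{(j+1)}\big\rangle\Big),\qquad\theta=\frac{s-s_j}{s_{j+1}-s_j}.
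\end{equation}
On $\{s=s_{j+1}\}$ both adjacent layers give $\vartheta=\langle2^{j+1}z^{(j+1)}\rangle$. Thus $\vartheta$ is locally Lipschitz in $\mathcal N$. The function $\xi$ jumps between layers, which will not matter.

The $j$-th layer splits into finitely many cells of equal volume, on each of which $z_0$ has constant sign and the two brackets in \eqref{twist} are affine. The map
$$
\Xi=(s,\vartheta,\xi,z_3,\dots,z_{n-1})
$$
is bi-Lipschitz from each cell onto $(s_j,s_{j+1})\times(0,\pi)^2\times\T^{n-3}$, with $|\det D\Xi|=2^{2j+1}$. In particular, $(s,\vartheta)$ carries the normalized measure of $\mathcal N$ to that of $D$. On each cell set
\begin{equation}\label{Am}
\widehat A_m=(D\Xi)^{-1}H(D\Xi)^{-\top},\qquad H=\operatorname{diag}\Big(1+\varepsilon\chi_m(s,\vartheta),\frac2{\cos^2s},\frac1{\cos^2s},1,\dots,1\Big).
\end{equation}
In the $j$-th layer, $\cos s$ is comparable to $2^{-j}$ and $|\nabla\vartheta|+|\nabla\xi|\le C2^j$. Hence $H^{-1/2}D\Xi$ is bounded and the modulus of its determinant is bounded below, uniformly in $j$ and $m$. It follows that $\widehat A_m$ is uniformly elliptic, with constants depending only on $n$.

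For $v\in H^1(\mathcal N)$, let $h(v)$ be the mean of the trace of $v$ over $\partial\mathcal N$.

\begin{lemma}\label{lift}
Let $(\lambda,\Phi)$ be an eigenpair of $q_m$ and let $\widehat\Phi=\Phi(s,\vartheta)$. Then $\widehat\Phi\in H^1_0(\mathcal N)$, $\|\widehat\Phi\|_{L^2(\mathcal N)}=1$, and
\begin{equation}\label{key}
\int_{\mathcal N}\widehat A_m\nabla v\cdot\nabla\widehat\Phi=\lambda\int_{\mathcal N}v\,\widehat\Phi-\lambda(\Phi,1)\,h(v)\qquad\forall\,v\in H^1(\mathcal N).
\end{equation}
\end{lemma}

\begin{proof}
The map $(s,\vartheta)$ is locally Lipschitz and preserves measure. Approximating $\Phi$ by smooth functions, we see that $\widehat\Phi\in H^1_{\rm loc}(\mathcal N)$ and that the chain rule holds. By \eqref{Am}, the energy of $\widehat\Phi$ equals $q_m(\Phi,\Phi)<\infty$. Its $L^2$ norm on $\{|z_0|=s\}$ tends to zero as $s\to\pi/2$. Hence $\widehat\Phi\in H_0^1(\mathcal N)$.

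For $s_j<s<s_{j+1}$, let $\bar v(s,\vartheta)$ be the mean of $v\circ\Xi^{-1}$ over $(\xi,z_3,\dots,z_{n-1})$ and over all cells of the $j$-th layer. This averaging commutes with $\partial_s$ and $\partial_\vartheta$, so $\bar v$ is of class $H^1$ in each strip $(s_j,s_{j+1})\times(0,\pi)$. For $g\in C([0,\pi])$ we have
\begin{equation}\label{slice}
\frac1\pi\int_0^\pi\bar v(s,\vartheta)g(\vartheta)\,d\vartheta=\text{the mean of }v\,g(\vartheta)\text{ over }\{|z_0|=s\}.
\end{equation}
The right-hand side is continuous in $s$. Therefore the traces of $\bar v$ from adjacent strips agree.

The matrix $H$ is diagonal and depends only on $(s,\vartheta)$. Jensen's inequality then gives $q_m(\bar v,\bar v)\le\int_{\mathcal N}\widehat A_m\nabla v\cdot\nabla v$, so $\bar v\in\mathcal W$. For the same reason,
$$
\int_{\mathcal N}\widehat A_m\nabla v\cdot\nabla\widehat\Phi=q_m(\bar v,\Phi),\qquad\int_{\mathcal N}v\,\widehat\Phi=(\bar v,\Phi).
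$$
The trace of $\bar v$ at $s=\pi/2$ is a constant, and this constant is $h(v)$ by \eqref{slice} with $g=1$. Thus $\bar v-h(v)\in\mathcal V$, and $q_m(\bar v,\Phi)=\lambda(\bar v-h(v),\Phi)$. This is \eqref{key}.
\end{proof}

We now place $\mathcal N$ in the unit ball $\mathbb B$ of $\R^n$. Embed $\T^{n-1}$ smoothly in $\mathbb B$. Let $\Psi_0(r,z)$ be tubular coordinates around it, and let $\mathcal J(r,z)>0$ be the modulus of their Jacobian. For a small $a>0$, define $r=r(z_0,z)$ by $\int_0^r\mathcal J(r',z)\,dr'=az_0$, and put $\Psi(z_0,z)=\Psi_0(r,z)$. Then $\Psi$ embeds $\overline{\mathcal N}$ in $\mathbb B$ with constant Jacobian. Set
$$
A_m=(D\Psi\,\widehat A_m\,D\Psi^\top)\circ\Psi^{-1}\ \text{ in }\Psi(\mathcal N),\qquad A_m=I\ \text{ elsewhere in }\mathbb B.
$$
There is $\kappa_0=\kappa_0(n)$ such that $A_m\in\mathcal M_{\kappa_0}(\mathbb B)$ for all $m$. As the Jacobian is constant, composition with $\Psi$ turns solutions of the heat equation for $A_m$ into solutions for $\widehat A_m$. We write $h(v)$ for $h(v\circ\Psi)$. It is the mean of $v$ with respect to a fixed probability measure on the hypersurface $\Psi(\partial\mathcal N)$.

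\begin{proposition}\label{rec}
Let $0<\sigma\le\tau/8$. Then
$$
\lim_{m\to\infty}\ \sup\Big\{\Big|\int_{-\sigma}^0h(v(t))\,dt\Big|\ \Big|\ v\in\mathcal K(A_m,\mathbb B,\tau),\ v(0)=0\Big\}=0.
$$
\end{proposition}

\begin{proof}
Here $C$ may depend on $n$ and $\tau$, but not on $m$ or $v$. The trace theorem gives $\|h(v)\|_{L^2(-\tau,0)}\le C$. Let $\lambda\in\Lambda_m$ and $\Phi$ be as in Lemma \ref{mom}, and put $Z(t)=\int_{\mathcal N}(v(t)\circ\Psi)\,\widehat\Phi$. By Lemma \ref{lift},
$$
Z'=-\lambda Z+\lambda(\Phi,1)\,h(v(t)),\qquad Z(0)=0,\qquad|Z(-\tau)|\le C.
$$
Consequently,
$$
\Big|\int_{-\tau}^0e^{\lambda t}h(v(t))\,dt\Big|=\frac{e^{-\lambda\tau}|Z(-\tau)|}{\lambda|(\Phi,1)|}\le Ce^{-\lambda\tau+5\sqrt\lambda}.
$$
Multiplying by $|c_\lambda|$ and summing, we get
$$
\Big|\int_{-\sigma}^0h(v(t))\,dt\Big|\le C\|P_m-\chi_{(0,\sigma)}\|_{L^2(0,\tau)}+C\sum_{\lambda\in\Lambda_m}e^{-\lambda\tau/2+5\sqrt\lambda}.
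$$
Both terms tend to zero by Lemma \ref{mom}.
\end{proof}

\subsection{Preliminaries on homogenization}

We use the following standard facts on $H$-convergence in a bounded open set $U$ (see \cite[Ch.~1]{Allaire}).
\begin{itemize}
\item[(H1)] $H$-convergence is compact and metrizable on $\mathcal M_\kappa(U)$. It is local, and it is implied by convergence in $L^1$.
\item[(H2)] If $A^k$ $H$-converges to $A$, $f_k\rightharpoonup f$ in $H^1(U)$ and $\dv(A^k\nabla f_k)$ converges in $H^{-1}(U)$, then $A^k\nabla f_k\rightharpoonup A\nabla f$ in $L^2(U)$.
\item[(H3)] If $A^k$ $H$-converges to $A$, then any weak-$*$ limit of $A^k$ is at least $A$, and any weak-$*$ limit of $(A^k)^{-1}$ is at least $A^{-1}$.
\end{itemize}
We also need the theorem of Marino and Spagnolo (\cite{MS}): there is $\kappa_n\ge\kappa_0$, depending only on $n$ and $\kappa_0$, such that every element of $\mathcal M_{\kappa_0}(\mathbb B)$ is an $H$-limit of elements of $\mathcal S_{\kappa_n}(\mathbb B)$. This defines the constant of Theorem \ref{BU}. From now on $\kappa\ge\kappa_n$.

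Every element of $\mathcal S_\kappa(U)$ is in turn an $H$-limit of elements of $\mathcal T_\kappa(U)$. Indeed, a periodic array of cubes of conductivity $\kappa$ in a background of conductivity $\kappa^{-1}$ has a scalar effective conductivity, by symmetry. This conductivity varies continuously from $\kappa^{-1}$ to $\kappa$ with the size of the cubes. So the claim holds for constants, and (H1) extends it to step functions and then to all of $\mathcal S_\kappa(U)$. In particular,
\begin{equation}\label{two}
\text{each $A_m$ is an $H$-limit of elements of }\mathcal T_\kappa(\mathbb B).
\end{equation}

\begin{lemma}\label{comp}
Suppose that $A^k$ $H$-converges to $A$ in $\mathcal M_\kappa(B)$, and let $v_k\in\mathcal K(A^k,B,\tau)$. Then a subsequence of $(v_k)$ converges locally uniformly on $(-\tau,0]\times B$ to an element of $\mathcal K(A,B,\tau)$.
\end{lemma}

\begin{proof}
A subsequence converges locally uniformly, and weakly in $L^2(-\tau,0;H^1(B))$, to some $v$ of norm at most one. For $g\in C_0^\infty(-\tau,0)$, the functions $f_k=\int gv_k\,dt$ satisfy $\dv(A^k\nabla f_k)=-\int g'v_k\,dt$. The right-hand side converges weakly in $L^2(B)$, hence strongly in $H^{-1}(B)$. By (H2) we may pass to the limit, so $v_t=\dv(A\nabla v)$.
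\end{proof}

\subsection{The generic set}

Let $B\Subset\Omega$ be a ball with rational centre and radius, and let $B'$ be the closed concentric ball of half the radius. Let $\tau,\sigma,\eta$ be positive rationals with $\sigma\le\tau/8$. We define two subsets of $\mathcal M_\kappa(\Omega)$.
\begin{itemize}
\item $\mathcal O_1(B,\tau,\eta)$ consists of those $A$ for which
$$
v\in\mathcal K(A,B,\tau),\quad|\{x\in B\;|\;v(0,x)=0\}|\ge\eta\quad\Longrightarrow\quad\max_{B'}|v(0)|<\eta.
$$
\item $\mathcal O_2(B,\tau,\sigma,\eta)$ consists of those $A$ for which
$$
v\in\mathcal K(A,B,\tau),\quad v(0)=0\text{ in }B\quad\Longrightarrow\quad\max_{B'}\Big|\int_{-\sigma}^0v\,dt\Big|<\eta.
$$
\end{itemize}

\begin{lemma}\label{dense}
The sets $\mathcal O_1\cap\mathcal X$ and $\mathcal O_2\cap\mathcal X$ are open and dense in $\mathcal X$.
\end{lemma}

\begin{proof}
\emph{Openness.} By Lemma \ref{comp}, the complements of $\mathcal O_1$ and $\mathcal O_2$ are closed under $H$-convergence. For $\mathcal O_1$, note that the upper limit of the zero sets of $v_k(0)$ has measure at least $\eta$, and that the limit function vanishes on it. Thus both sets are $H$-open, and hence $L^1$-open.

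\smallskip
\emph{Density of $\mathcal O_1$.} If $A$ is real analytic, local solutions are analytic in $x$ at each time (\cite{Eidelman}). This includes the final time, because a solution can be continued locally beyond it by solving the Cauchy problem for a cut-off of the solution. Hence every analytic $A\in\mathcal M_\kappa(\Omega)$ belongs to $\mathcal O_1$. Extending $A$ by $I$ and convolving with Gaussians gives density in $\mathcal M_\kappa(\Omega)$ and in $\mathcal S_\kappa(\Omega)$.

Now let $aI\in\mathcal T_\kappa(\Omega)$. Take an analytic $\tilde aI\in\mathcal S_\kappa(\Omega)$ close to it in $L^1$, and $a_kI\in\mathcal T_\kappa(\Omega)$ that $H$-converge to $\tilde aI$. Then $a_kI\in\mathcal O_1$ for large $k$. We have $|a_k-a|=\kappa-a_k$ on $\{a=\kappa\}$, and $|a_k-a|=\kappa-a_k^{-1}$ on $\{a=\kappa^{-1}\}$. By (H3),
$$
\limsup_{k\to\infty}\|a_k-a\|_{L^1}\le\int_{\{a=\kappa\}}(\kappa-\tilde a)+\int_{\{a=\kappa^{-1}\}}(\kappa-\tilde a^{-1})\le\kappa^2\|\tilde a-a\|_{L^1}.
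$$
This gives density in $\mathcal T_\kappa(\Omega)$.

\smallskip
\emph{Density of $\mathcal O_2$.} Write $V=\int_{-\sigma}^0v\,dt$. By the uniform H\"older estimate there is $r>0$, smaller than the radius of $B'$, such that
\begin{equation}\label{osc}
|V(x)-V(x')|\le\eta/2\qquad\text{for }x\in B',\ |x-x'|\le r.
\end{equation}
The same $r$ works for all conductivities $A'\in\mathcal M_\kappa(B)$ and all $v\in\mathcal K(A',B,\tau)$.

Let $A\in\mathcal X$. Choose a finite $r/2$-net $\{x_i\}$ in $B'$. Then choose $\rho<r/2$ so small that the balls $B_i=B(x_i,\rho)$ are disjoint and their total measure is as small as we wish. Put
$$
A_m'(x)=A_m\big((x-x_i)/\rho\big)\ \text{ in }B_i,\qquad A_m'=A\ \text{ outside }\textstyle\bigcup_iB_i.
$$
Let $v\in\mathcal K(A'_m,B,\tau)$ with $v(0)=0$. Up to a constant factor depending only on $\rho$ and $n$, the function $v(\rho^2t,x_i+\rho x)$ belongs to $\mathcal K(A_m,\mathbb B,\tau/\rho^2)$. We apply Proposition \ref{rec} with $\tau/\rho^2$ and $\sigma/\rho^2$. For $m$ large, independently of $v$, the mean of $V$ over a hypersurface in each $B_i$ has modulus less than $\eta/2$. By \eqref{osc}, $\max_{B'}|V|<\eta$. Thus $A_m'\in\mathcal O_2$.

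Since $\mathcal O_2$ is $H$-open, \eqref{two} and (H1) allow us to replace $A'_m$ by a two-phase medium in each $B_i$ while staying in $\mathcal O_2$. The resulting field belongs to $\mathcal X$ and agrees with $A$ outside $\bigcup_iB_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BU}]
Let $\mathcal G$ be the intersection of $\mathcal X$ with all the countably many sets $\mathcal O_1$ and $\mathcal O_2$. By Lemma \ref{dense} and Baire's theorem, it is a dense $G_\delta$ subset of $\mathcal X$.

Let $A\in\mathcal G$, and let $v$ solve \eqref{local} with $v(t_1)$ vanishing on a set of positive measure. For a rational ball $B\Subset U$ and a rational $\tau<t_1-t_0$, a nonzero multiple of $v(t_1+\cdot)$ lies in $\mathcal K(A,B,\tau)$.

Letting $\eta\to0$ in the definition of $\mathcal O_1$, we see that $v(t_1)=0$ on $B'$ whenever $v(t_1)$ vanishes on a subset of $B$ of positive measure. Hence the interior of the zero set of $v(t_1)$ is nonempty and relatively closed in $U$. Therefore $v(t_1)=0$ in $U$.

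Letting $\eta\to0$ in the definition of $\mathcal O_2$, we now get $\int_{t_1-\sigma}^{t_1}v\,dt=0$ in $U$ for every rational $\sigma<(t_1-t_0)/8$. So $v=0$ on $[t_1-(t_1-t_0)/8,\,t_1]\times U$. Iterating this argument exhausts $(t_0,t_1]$.
\end{proof}

\subsection{Consequences for controllability}

\begin{proof}[Proof of Theorem \ref{NC} (ii)]
Suppose that $u$ vanishes outside $F$ and that $y(T)=0$. Let $\gamma$ evade $F$. By compactness there are times $0=t_0<\dots<t_N=T$ and balls $B_k\Subset\Omega$ such that $\gamma([t_{k-1},t_k])\subset B_k$ and $[t_{k-1},t_k]\times B_k$ misses $F$.

In each of these cylinders $y$ solves the homogeneous equation. Theorem \ref{BU} gives $y=0$ in the last one. Hence $y(t_{N-1})$ vanishes on the nonempty open set $B_{N-1}\cap B_N$, and Theorem \ref{BU} applies to the preceding cylinder. By backward induction and continuity in $L^2(\Omega)$, we get $y_0=0$ in $B_1$, which is a neighbourhood of $\gamma(0)$. This proves (ii).

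The final assertions follow from (i), from (ii) applied to $\overline{F_{1/k}}$, and from the identity $E(F)=\bigcup_kE(\overline{F_{1/k}})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (i), the constant paths in $\Omega\setminus\overline\omega$ evade $[0,T]\times\overline\omega$.

For (ii), let $\Gamma$ be the path of the centre, and take a closed ball $\overline{B(x_0,R)}\subset\Omega$ with $R>r$. Choose a polygonal path $\widetilde\Gamma$ that avoids $x_0$ and satisfies $|\widetilde\Gamma-\Gamma|<R-r$. The path
$$
\gamma=x_0-R\,\frac{\widetilde\Gamma-x_0}{|\widetilde\Gamma-x_0|}
$$
satisfies $|\gamma-\Gamma|>r$ at all times. So it evades the moving ball, and Theorem \ref{NC} (ii) applies.

For (iii), let a solution $w$ of \eqref{adj} vanish on a subset of $Q$ of positive measure. By Fubini's theorem, $w(t_*)$ vanishes on a set of positive measure for some $t_*\in(0,T)$. Theorem \ref{BU}, applied to $w(T-\cdot)$, gives $w=0$ on $[t_*,T)\times\Omega$. Hence $w_T=0$, which is the dual form of approximate controllability.
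\end{proof}

\section{Further comments}\label{s5}

We close with the limits of the method and some questions it raises.

\begin{itemize}
\item The construction \eqref{twist} uses the three coordinates $s$, $\vartheta$ and $\xi$, and says nothing about $n=2$. For $n=1$, Theorem \ref{BU} is false by \cite{AE}.

\item The maps $\mathsf R_\theta$ have a fixed distortion, which is why $\kappa$ must be large. We do not know whether Theorem \ref{BU} holds for every $\kappa>1$, or for generic continuous or H\"older continuous conductivities. It fails for Lipschitz ones, by the classical null controllability results.

\item Theorem \ref{NC} characterizes null controllability from all neighbourhoods of $F$. It does not decide what happens from a given open region when some path avoids the region but every path meets its closure.

\item For a single $A\in\mathcal G$, Corollary \ref{cor} gives approximate controllability from any set of positive measure, but the Baire argument gives no bound on the cost. It would be interesting to find explicit conductivities with the property of Theorem \ref{BU} and to quantify that property for them.
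\end{itemize}

\begin{thebibliography}{99}

\bibitem{AE} G. Alessandrini and L. Escauriaza. \emph{Null-controllability of one-dimensional parabolic equations.} ESAIM Control Optim. Calc. Var. 14 (2008), 284--293.

\bibitem{Allaire} G. Allaire. \emph{Shape Optimization by the Homogenization Method.} Springer, New York, 2002.

\bibitem{BDL} A. Benabdallah, Y. Dermenjian and J. Le Rousseau. \emph{On the controllability of linear parabolic equations with an arbitrary control location for stratified media.} C. R. Acad. Sci. Paris, Ser. I 344 (2007), 357--362.

\bibitem{Holder} \emph{Boundary measurements and unique continuation for scalar H\"older conductivities.} Preprint, arXiv:2612.10207.

\bibitem{CRZ} F. W. Chaves-Silva, L. Rosier and E. Zuazua. \emph{Null controllability of a system of viscoelasticity with a moving control.} J. Math. Pures Appl. 101 (2014), 198--222.

\bibitem{Depauw} N. Depauw. \emph{Non unicit\'e des solutions born\'ees pour un champ de vecteurs BV en dehors d'un hyperplan.} C. R. Math. Acad. Sci. Paris 337 (2003), 249--252.

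\bibitem{DOP} A. Doubova, A. Osses and J.-P. Puel. \emph{Exact controllability to trajectories for semilinear heat equations with discontinuous diffusion coefficients.} ESAIM Control Optim. Calc. Var. 8 (2002), 621--661.

\bibitem{Eidelman} S. D. Eidelman. \emph{Parabolic Systems.} North-Holland, Amsterdam, 1969.

\bibitem{ESS} L. Escauriaza, G. Seregin and V. \v Sver\'ak. \emph{Backward uniqueness for parabolic equations.} Arch. Ration. Mech. Anal. 169 (2003), 147--157.

\bibitem{FZ} E. Fern\'andez-Cara and E. Zuazua. \emph{On the null controllability of the one-dimensional heat equation with BV coefficients.} Comput. Appl. Math. 21 (2002), 167--190.

\bibitem{Filonov} N. Filonov. \emph{Second-order elliptic equation of divergence form having a compactly supported solution.} J. Math. Sci. 106 (2001), 3078--3086.

\bibitem{FI} A. V. Fursikov and O. Yu. Imanuvilov. \emph{Controllability of Evolution Equations.} Lecture Notes Series 34, Seoul National University, 1996.

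\bibitem{GI} S. Guerrero and O. Yu. Imanuvilov. \emph{Remarks on non controllability of the heat equation with memory.} ESAIM Control Optim. Calc. Var. 19 (2013), 288--300.

\bibitem{HP} A. Halanay and L. Pandolfi. \emph{Lack of controllability of the heat equation with memory.} Systems Control Lett. 61 (2012), 999--1002.

\bibitem{Jones} B. F. Jones, Jr. \emph{A fundamental solution for the heat equation which is supported in a strip.} J. Math. Anal. Appl. 60 (1977), 314--324.

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva. \emph{Linear and Quasilinear Equations of Parabolic Type.} American Mathematical Society, Providence, RI, 1968.

\bibitem{LR} G. Lebeau and L. Robbiano. \emph{Contr\^ole exact de l'\'equation de la chaleur.} Comm. Partial Differential Equations 20 (1995), 335--356.

\bibitem{LRR} J. Le Rousseau and L. Robbiano. \emph{Local and global Carleman estimates for parabolic operators with coefficients with jumps at interfaces.} Invent. Math. 183 (2011), 245--336.

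\bibitem{MS} A. Marino and S. Spagnolo. \emph{Un tipo di approssimazione dell'operatore $\sum D_i(a_{ij}(x)D_j)$ con operatori $\sum D_j(\beta(x)D_j)$.} Ann. Scuola Norm. Sup. Pisa 23 (1969), 657--673.

\bibitem{MZ} S. Micu and E. Zuazua. \emph{On the lack of null-controllability of the heat equation on the half-line.} Trans. Amer. Math. Soc. 353 (2001), 1635--1659.

\bibitem{MR} J. Mikusi\'nski and C. Ryll-Nardzewski. \emph{A theorem on bounded moments.} Studia Math. 13 (1953), 51--55.

\bibitem{Miller} K. Miller. \emph{Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients.} Arch. Rational Mech. Anal. 54 (1974), 105--117.

\bibitem{OpenAI} OpenAI. \emph{Nonuniqueness for bounded measurable scalar conductivities in three dimensions.} Preprint, 2026, github.com/openai/math.

\bibitem{Plis} A. Pli\'s. \emph{On non-uniqueness in Cauchy problem for an elliptic second order differential equation.} Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys. 11 (1963), 95--100.

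\bibitem{Szego} G. Szeg\H o. \emph{Orthogonal Polynomials,} 4th ed. American Mathematical Society, Providence, RI, 1975.

\end{thebibliography}
\end{document}
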